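# Divisors of small height in a given class over function fields

Claude

*Autonomous unpublished manuscript*

## Introduction

One of the first uses of the geometry of numbers is to find a small representative in every ideal class. Over a function field the Riemann–Roch Theorem does this job. It is natural to ask whether the resulting bound is close to the truth, and how many representatives of a given size a class contains. To discuss these questions we need some notation.

Let $K$ be a function field with field of constants $\mathbb F_q$, genus $g\ge1$, class number $J$ and zeta function $\zeta_K$. A divisor of degree 0 is uniquely a difference $D_+-D_-$ of effective divisors with disjoint supports, and we call $\deg D_+$ its *height*. The height of $\alpha\in K^*$ is that of its divisor.

**Definition.** For a divisor $E$ of degree 0 and an integer $m\ge0$, $N(E,m)$ is the number of divisors of height $m$ linearly equivalent to $E$.

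Every class of degree $g$ is effective, so every class of degree 0 contains a divisor of height at most $g$. Over $\overline{\mathbb F}_q$ height $\lceil g/2\rceil$ suffices, but the divisors so obtained need not be defined over $\mathbb F_q$. For fixed $K$ and $m\to\infty$ we have
$$N(E,m)\sim\frac{Jq^{2(m+1-g)}}{(q-1)^2\zeta_K(2)}.\tag1$$
When $E=0$ this is the analog of Schanuel's theorem due to DiPippo [D] and Wan [Wa]; see [T] for twisted heights. Thunder and Widmer [TW] made the error term for $E=0$ explicit in the genus when $m\ge 2g-1$.

The Riemann Hypothesis gives (1) with an error $O(c^gq^m)$. Here and below $c$ denotes a positive absolute constant, not always the same one. The main term is roughly $q^{2m-g}$, so this method also stops at $m=g$. Even the existence of one non-constant element of height at most $g$, for all $g\ge5$, is a recent theorem of Faber, Grantham and Howe [FGH].

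The closest earlier work concerns hyperelliptic fields. There Shende and Tsimerman [ST] and Sawin [Sa2] counted points on intersections of theta loci translated by a class with no small representative. We know of no improvement of the bound $g$ by a constant factor for general fields. Our aim is to give one for every field with sufficiently many constants.

**Theorem 1.** *Every divisor of degree 0 of $K$ is linearly equivalent to a divisor of height at most*
$$\Big(\frac{29}{30}+\frac{c}{\log q}\Big)g+2 .$$

This says nothing new when $q$ is small, and we do not claim that $29/30$ is optimal. We will see that it cannot be replaced by any number less than $2/3$.

Theorem 1 comes from an extension of (1) to heights below the genus. Some exceptions are unavoidable, since a subfield of index 2 and genus $g'$ contributes about $q^{m-g'}$ to $N(0,m)$ for even $m>4g'$. Such subfields turn out to be the only obstacle.

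**Definition.** If $E$ is not equivalent over $\overline{\mathbb F}_q$ to a divisor of height at most $2g/5$, set $\gamma=g/15$. Otherwise let $\gamma$ be the minimum of $g/15$ and the genera of all subfields $K'\supset\mathbb F_q$ with $[K:K']=2$.

**Theorem 2.** *For all divisors $E$ of degree 0 and all integers $m$ with $g/2\le m\le 3g/2$,*
$$N(E,m)=\frac{Jq^{2(m+1-g)}}{(q-1)^2\zeta_K(2)}+O\big(c^gq^{m+1-\gamma/2}\big),$$
*where the implicit constant is absolute.*

No assumption is made on the gonality of $K$ or on the characteristic.

Theorem 2 also produces small generators. Widmer [Wi] showed that an extension $K/k$ of function fields with the same constants has a generator of height at most $g+O(1)$, where the implicit constant depends on $k$ and $[K:k]$. For quadratic extensions of $\mathbb F_q(T)$ this is best possible.

**Corollary.** *Suppose $q,g\ge c$ and that $K$ has no subfield of index 2 and genus less than $g/15$ containing $\mathbb F_q$. If $\mathbb F_q\subset k\subset K$ and $[K:k]\le g$, then $K=k(\alpha)$ for some $\alpha$ of height at most $31g/32$.*

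We end the introduction with some more notation. Let $C$ be the curve of $K$, $C_r$ its $r$th symmetric power and $W$ a canonical divisor. For a divisor $M$ we write $H^0(M)$ for its space of sections and $l(M)$ for the dimension of this space. A non-zero $\eta\in H^0(M)$ has an effective divisor $(\eta)\in|M|$.

The next section describes the method and states its main ingredient. That is proved in the section following, and the results above are deduced in the last one.

## Outline of the proof

We first work over $\mathbb F_Q$, where $Q=q^\nu$ is arbitrary. Until the last section, constants implied by $\ll$ may depend on $C$ and $E$, but on nothing else. For an effective divisor $F$ over $\mathbb F_Q$, let $\tau_d(F)$ be the number of divisors $0\le D\le F$ of degree $d$ over $\mathbb F_Q$. Set
$$\Delta_d=\tau_d-\tau_{d-1},\qquad S_d=\sum_{0\ne\eta\in H^0(W+E)}\Delta_d\big((\eta)\big).$$
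As in [TW], Möbius inversion and Riemann–Roch duality separate the main term in (1) from an error term. Ours is a combination of the sums $S_d$. The trivial bound $S_d\ll Q^g$ corresponds to the barrier $m=g$, and our efforts go into beating it.

**Theorem 3.** *If $g/3\le d\le 2g-1-g/3$, then $S_d\ll Q^{g+1-\gamma/2}$.*

Theorem 3 bounds the absolute values of certain Frobenius eigenvalues. An estimate of Katz bounds their number, and this lets us return to $Q=q$.

The sum of $\tau_d$ counts the points of a local complete intersection, whose cohomology in low degrees is given by a Lefschetz theorem. When the singular locus is small this determines the count, as in the work of Hooley and Katz [H] and of Sawin [Sa1]. Our singular locus may have bounded codimension, however.

We therefore apply the trace formula to a truncation of the dualizing complex. This evaluates a count in which the singular points are weighted. The weight of a pair $(D,\eta)$ depends only on $\eta$ and the common part $R$ of $D$ and $(\eta)-D$, and it has a short Fourier expansion in $\eta$. The singular points thus contribute twisted sums of the original shape over $H^0(W+E-2R)$. We repeat the process until $R$ is large enough for a refinement of Clifford's Theorem to give a saving.

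We use the following facts about $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\nmid q$. Cohomology is always geometric, $\mathbb D$ is Verdier duality, and $\operatorname{tr}_{\mathcal G}$ is the trace function of $\mathcal G$, viewed as complex valued.

**(A)** ([BBD], [KW]) On a local complete intersection of pure dimension $n$, the sheaf $\overline{\mathbb Q}_\ell[n]$ is perverse of weights $\le n$. Mixed perverse sheaves have a weight filtration, compatible with shifted smooth pullback. Proper direct images preserve upper and lower bounds for weights. A perverse sheaf with support of dimension $\le z$ has no cohomology in degrees $<-z$. On an affine variety it has no compactly supported cohomology in negative degrees.

**(B)** ([L], [KW]) The Fourier transform on a vector bundle of rank $N$ preserves perversity and raises weights by $N$. It commutes with proper direct image in the base, and with $\mathbb D$ up to sign and twist. The transform of the constant sheaf on a subbundle is supported on the annihilator.

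**(C)** ([SFFK, §§6–7]) Complexes on quasi-projective varieties have a *complexity*. It bounds their Betti numbers and, for a simple perverse sheaf, the degree of the support. Bounded complexity is preserved by the six operations along maps of bounded degree, by the Fourier transform, and by passage to subquotients of perverse cohomology sheaves. The lengths of these sheaves are bounded as well. A perverse sheaf of bounded complexity and weights $\le v$ satisfies $\sum_x|\operatorname{tr}_{\mathcal G}(x)|^2\ll Q^v$. Hence for any set $X$ of rational points
$$\sum_{x\in X}|\operatorname{tr}_{\mathcal G}(x)|\ll Q^{v/2}|X|^{1/2}.\tag2$$

The varieties to which we apply (C) lie in finitely many algebraic families determined by $C$ and $E$, so all resulting constants are uniform.

## Proof of Theorem 3

We may assume $\gamma>2$, so that $g>30$. Since $S_{2g-1-d}=-S_d$, we may also assume $d\le g-1$. We begin with the only step in which $\gamma$ plays a role.

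**Lemma 1.** *There are integers $1\le s_0\le s_1<g$ with $s_0<g/5+1$ such that the following hold over $\overline{\mathbb F}_q$.*

*(a) If $B\ge0$ has degree $s$ with $s_0\le s\le s_1$, then $l(W+E-2B)\le g+1-s-\gamma$.*

*(b) If $A\ge0$ has degree $a<s_0$, then the divisors in $|W+E-2A|$ which contain $2R$ for some $R\ge0$ of degree $>s_1-a$ form a set of dimension at most $g-s_0-\gamma$.*

*Proof.* Suppose first that $E$ is not equivalent to a divisor of height $\le2g/5$. Take $s_0=\lceil g/15\rceil$ and $s_1=\lfloor g/5\rfloor$. For $s\le s_1$ we have $l(2B-E)=0$, whence $l(W+E-2B)=g-1-2s$. This gives (a). In (b) we may shrink $R$ to degree $s_1-a$, so the dimension is at most $s_1+(g-2-2s_1)\le g-s_0-\gamma$.

In the other case take $s_0=\lceil g/5\rceil$ and $s_1=\lfloor4g/5\rfloor$. We claim that
$$l(D)\le\tfrac12\deg D-\gamma+2\qquad\text{if }\ 2g/5-2\le\deg D\le8g/5.\tag3$$
By Riemann–Roch we may assume $b=\deg D\le g-1$, and clearly also $\rho=l(D)-1\ge1$. Let $j$ be the degree of the map given by $|D|$ onto its image.

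If $j\ge3$, then $\rho\le b/3$. If $j=1$, then $\rho\le(b+1)/3$, since otherwise Castelnuovo's bound gives $g\le b-1$. (That bound holds in all characteristics; see [R].) If $j=2$ and the image has geometric genus $g'$, then $\rho\le\max(b/4,\,b/2-g')$ by Clifford's Theorem and Riemann–Roch.

In the last case $g'\ge\gamma$. Indeed, two distinct subfields of index 2 and genus $g'$ force $g\le4g'+1$ by the Castelnuovo–Severi inequality [S, Theorem 3.11.3]. So if $g'<g/15$, the subfield is Galois stable and descends to $\mathbb F_q$. In every case (3) follows.

Part (a) is immediate from (3). For (b), write the divisor as $2R+F$ and put $s=a+\deg R$. Then $4g/5<s<g$ and $\deg F=2g-2-2s$. Given $F$, there are finitely many possible classes for $R$, and (3) applies to each of them. The dimension is therefore at most
$$2g-2-2s+s/2-\gamma+1<4g/5-\gamma-1\le g-s_0-\gamma.\qquad\square$$

Now let $M=W+E-2A$, where $A\ge0$ is defined over $\mathbb F_Q$ and has degree less than $s_0$. Let $V\subseteq H^0(M)$ be a subspace of codimension at most 1, and write $\dim V=n+1$. For $0\le r\le\deg M$ set
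$$Y_r=\{(D,[\eta])\in C_r\times\mathbb P(V):D\le(\eta)\}.$$
The map $Y_r\to\mathbb P(V)$ is a base change of the finite addition map $C_r\times C_{\deg M-r}\to C_{\deg M}$. Moreover, $Y_r$ is the zero scheme of a section of a bundle of rank $r$. Hence $Y_r$ is a local complete intersection of pure dimension $n$.

Fix an integer $t\ge1$. Let $\mathcal N_r$ be the part of weights $\le n-t$ of the perverse sheaf $\overline{\mathbb Q}_\ell[n]$ on $Y_r$, and let $\mathcal M_r$ be the quotient. At rational points of $Y_r$ define
$$\phi(D,\eta)=(-Q)^n\operatorname{tr}_{\mathbb D\mathcal M_r}(D,[\eta]).$$
Since $Y_0=\mathbb P(V)$ is smooth, $\phi(0,\eta)=1$.

**Lemma 2.** *Let $(D,[\eta])$ be a geometric point of $Y_e$, and set $R=\min(D,(\eta)-D)$ and $r=\deg R$. Then $(D,[\eta])$ is in the support of $\mathcal N_e$ if and only if $(R,[\eta])$ is in the support of $\mathcal N_r$. If the point is rational, then $\phi(D,\eta)=\phi(R,\eta)$.*

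*Proof.* Put $D'=(\eta)-D$, and let $\Sigma$ be the set of points at which the multiplicity of $D$ is at most that of $D'$. Write $D=R_1+B_1$ and $D'=R_2+B_2$, with $R_1,B_2$ supported on $\Sigma$ and $B_1,R_2$ supported off $\Sigma$. Then $R=R_1+R_2$.

Consider the scheme of all decompositions of a member of $\mathbb P(V)$ into four effective divisors of these degrees. It maps to $Y_e$ via $R_1+B_1$ and to $Y_r$ via $R_1+R_2$. Addition of divisors is étale at disjoint pairs, and the pairs $(R_1,B_1)$, $(R_2,B_2)$, $(R_1,R_2)$ and $(B_1,B_2)$ are all disjoint. So both maps are étale at our decomposition, which is rational whenever the given point is. The lemma follows, as duality and the weight filtration commute with étale pullback. $\square$

**Lemma 3.** *(a) The image in $C_r$ of the support of $\mathcal N_r$ has dimension at most $r-t$. In particular it is empty if $r<t$.*

*(b) Let $\psi$ be a non-trivial additive character of $\mathbb F_Q$. There are numbers $\beta(R,\xi)$, indexed by $R\in C_r(\mathbb F_Q)$ and $\xi\in V^*$, such that*
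$$\phi(R,\eta)=\sum_\xi \beta(R,\xi)\psi(\xi(\eta))\ \text{ whenever }R\le(\eta),\qquad\sum_{R,\xi}|\beta(R,\xi)|\ll Q^r.$$

*Proof.* Let $\widehat Y\subseteq C_r\times V$ be the kernel of the evaluation map from $V$ to the rank $r$ bundle with fibers $H^0(M|_R)$. Away from the zero section, $\widehat Y$ is a $\mathbb G_m$-bundle over $Y_r$. Let $\mathcal G$ be a simple constituent of ${}^p\mathcal H^{n+1}(\overline{\mathbb Q}_{\ell,\widehat Y})$, of weight $n+1-j$. We claim that the support of $\mathcal G$ has image of dimension $\le r-j$ in $C_r$, and that the Fourier transform of $\mathcal G$ has support of dimension $\le2r-j$ in $C_r\times V^*$.

To prove this we may extend the constants. Blow up the non-zero ideals of minors of the evaluation map and apply de Jong's theorem [dJ]. We get a generically finite surjection $f:X\to C_r$, with $X$ smooth and projective, on which these ideals become invertible. Their zeros lie in a strict normal crossings divisor $\bigcup X_i$. By row and column reduction, the evaluation map is then locally diagonal on $X$. Each diagonal entry is either zero or a unit times a monomial in the equations of the $X_i$.

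Put $X_I=\bigcap_{i\in I}X_i$, with $X_\emptyset=X$. The diagonal form shows that the kernel over the open stratum of $X_I$ extends to a subbundle $\mathcal K_I\subseteq X_I\times V$ of corank at most $r$. Filter by the strata, and resolve each extension by zero using the closed strata. This exhibits the constant sheaf on $\widehat Y\times_{C_r}X$ as a successive extension of the complexes
$$\overline{\mathbb Q}_{\ell,\ \mathcal K_I|X_{I'}}\big[-|I'\setminus I|\big],\qquad I\subseteq I'.$$
The direct image of such a complex in $C_r\times V$ is pure of weight $-|I'\setminus I|$.

Since $C_r$ is smooth, $\overline{\mathbb Q}_\ell$ is a direct summand of $Rf_*\overline{\mathbb Q}_\ell$. By proper base change, $\mathcal G$ therefore occurs in ${}^p\mathcal H^{n+1}$ of one of these direct images. Comparing weights gives $|I'\setminus I|=j$, so $\dim X_{I'}\le r-j$. This proves the first part of the claim. The second follows from (B), because the annihilator of $\mathcal K_I$ has rank at most $r$.

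Part (a) follows by taking $j\ge t$. For (b), note that for $\eta\ne0$ the function $\phi$ is the sum of $(-Q)^{n+1}\operatorname{tr}_{\mathbb D\mathcal G}$ over the constituents with $j<t$. The Fourier transform $\mathcal F$ of $\mathbb D\mathcal G$ is pure of weight $j$, and by Fourier inversion
$$(-Q)^{n+1}\operatorname{tr}_{\mathbb D\mathcal G}(R,\eta)=\sum_\xi\operatorname{tr}_{\mathcal F}(R,\xi)\psi(-\xi(\eta)).$$
By the claim and (C), the support of $\mathcal F$ has $\ll Q^{2r-j}$ rational points. Thus (2) gives $\sum|\operatorname{tr}_{\mathcal F}|\ll Q^r$. The variety $X$ was used only to bound dimensions, so the constant does not depend on it. $\square$

The next argument is in the spirit of Fulton and Lazarsfeld [FL].

**Lemma 4.** *Let $1\le e\le g-1$. If $i<\min(e,\deg M-g-1)$, then $H^i(Y_e)$ and $H^i(Y_{e-1})$ are isomorphic Frobenius modules.*

*Proof.* We show that for $0\le e\le g-1$ and $i<\deg M-g-1$,
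$$H^i(Y_e)\cong\bigoplus_{j\ge0}H^{i-2j}(C_e)(-j).\tag4$$
This suffices: $H^*(C_e)$ is the $e$th graded symmetric power of $H^*(C)$, and its part of degree $i$ is the same for all $e\ge i$.

The pairs of effective divisors of degrees $e$ and $2g-2-e$ with sum in $|W|$ form a variety of dimension $g-1$. Its fiber over a class of degree $e$ with $l=\rho+1\ge1$ has dimension $2\rho+g-1-e$. Such classes therefore form a set of dimension $\le e-2\rho$. In other words, $C_e\to\operatorname{Pic}^e$ is semismall.

Suppose first that $V=H^0(M)$. Choose a reduced rational divisor $B\ge0$ of large degree $b$, and let $Y^+$ be the variety of pairs of effective divisors $(D,F)$ with $\deg D=e$ and $D+F\sim M+B$. It is a projective bundle over $C_e$, of total dimension $\deg M+b-g$. So (4) holds for $Y^+$ in our range.

The projection $\pi(D,F)=F$ is a smooth base change of $C_e\to\operatorname{Pic}^e$. Hence $R\pi_*\overline{\mathbb Q}_\ell[\dim Y^+]$ is perverse. Now $Y_e$ is the locus $F\ge B$. Its complement is the preimage of a union of $b$ affine open sets, namely symmetric powers of $C\setminus\{x\}$ for $x\in B$. By (A) and Mayer–Vietoris, $H^i_c(Y^+\setminus Y_e)=0$ for $i\le\deg M-g$. This proves (4) in this case.

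Passing to a hyperplane $V$ removes an affine local complete intersection of pure dimension $l(M)-1\ge\deg M-g$. By (A) this does not change $H^i$ for $i<\deg M-g-1$. $\square$

For $0\le a\le s_1$ set
$$U(a)=\max_{A,\xi}\Big|\sum_{0\ne\eta\in H^0(W+E-2A)}\Delta_{d-a}\big((\eta)\big)\psi(\xi(\eta))\Big|,$$
where $A$ runs over the effective divisors of degree $a$ and $\xi$ over all linear forms, both defined over $\mathbb F_Q$.

**Lemma 5.** *For $0\le a<s_0$,*
$$Q^aU(a)\ll Q^{g+1-\gamma/2}+\sum_{s=a+1}^{s_1}Q^sU(s).$$

*Proof.* The function $\Delta_{d-a}((\eta))$ is invariant under scaling $\eta$. For $\xi\ne0$, the sum defining $U(a)$ is thus the untwisted sum over $\ker\xi$, minus $(Q-1)^{-1}$ times the untwisted sum over the complement. So it suffices to bound the untwisted sums over subspaces $V$ as above. Put
$$e=d-a,\qquad t=s_0-a,\qquad z=g-s_0-\gamma.$$
Clifford's Theorem gives $n\le g-1-a$. Since $z+t=g-a-\gamma$, we have
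$$Q^{n-\gamma/2}+Q^{(n+z+t)/2}\ll Q^{g-a-\gamma/2}.\tag5$$

Let $\Omega\subseteq\mathbb P(V)$ be the set of divisors containing some $2R$ with $\deg R>s_1-a$. By Lemma 1(b), $\dim\Omega\le z$. Consider a point in the support of $\mathcal N_e$ or $\mathcal N_{e-1}$ which is not above $\Omega$. By Lemmas 2 and 3(a) it satisfies $(\eta)\ge2R$, where $R$ has degree $r$ with $t\le r\le s_1-a$ and lies in a set of dimension $\le r-t$. By Lemma 1(a), such $[\eta]$ form a set of dimension at most
$$(r-t)+(g-a-r-\gamma)=z.$$
So both supports have dimension at most $z$.

By (A), it follows that $H^{i-n}(Y_e,\mathcal M_e)\cong H^i(Y_e)$ for $i<n-z-1$. Further, for every $i$ the group $H^{i-n}(Y_e,\mathcal M_e)$ has weights $\ge i-t+1$. The trace formula and duality give
$$\sum_{Y_e(\mathbb F_Q)}\phi=Q^n\sum_i(-1)^i\operatorname{Tr}\big(\mathrm{Frob}^{-1}\mid H^{i-n}(Y_e,\mathcal M_e)\big).$$
All of this holds for $e-1$ as well. When we subtract the two formulas, Lemma 4 cancels the terms with $i<\min(e,\ \deg M-g-1,\ n-z-1)$. As $g>30$, both $e-t=d-s_0$ and $\deg M-g-1-t=g-3-a-s_0$ are at least $\gamma$. The remaining terms are therefore bounded by (5), and
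$$\sum_{Y_e(\mathbb F_Q)}\phi-\sum_{Y_{e-1}(\mathbb F_Q)}\phi\ll Q^{g-a-\gamma/2}.\tag6$$

Let $\mu$ be the Möbius function on divisors, and for $2R\le(\eta)$ put
$$\theta(R,\eta)=\sum_{0\le R'\le R}\mu(R-R')\phi(R',\eta).$$
By Lemma 2, $\phi(D,\eta)$ is the sum of $\theta(R,\eta)$ over all $R\ge0$ with $R\le D\le(\eta)-R$. Multiplying (6) by $Q-1$, we get
$$\sum_{R\ge0}\ \sum_{\substack{0\ne\eta\in V\\(\eta)\ge2R}}\theta(R,\eta)\,\Delta_{e-\deg R}\big((\eta)-2R\big)\ll Q^{g+1-a-\gamma/2}.\tag7$$
The term $R=0$ is the sum we wish to bound.

The terms with $\deg R>s_1-a$ have $[\eta]\in\Omega$. Each $Y_{r'}$ has $\ll Q^z$ rational points above $\Omega$. On it, $\phi$ is up to sign the trace function of $\mathbb D\mathcal M_{r'}(-n)$, which has weights $\le n+t$. An effective divisor of degree at most $2g-2$ has boundedly many subdivisors. So by (2) these terms contribute $\ll Q^{1+(n+t+z)/2}$, which is acceptable by (5).

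Finally, let $\deg R=r$ with $1\le r\le s_1-a$. There are $\ll Q^{r-r'}$ effective divisors of degree $r-r'$. Hence Lemma 3(b) expands the functions $\theta(R,\cdot)$ in additive characters, with coefficients whose absolute values sum to $\ll Q^r$ over all $R$ of degree $r$. The indicator function of $V\cap H^0(M-2R)$ is an average of additive characters of $H^0(M-2R)$. These terms therefore contribute $\ll Q^rU(a+r)$, and the lemma follows from (7). $\square$

*Proof of Theorem 3.* For $s_0\le s\le s_1$, Lemma 1(a) and the trivial bound give $Q^sU(s)\ll Q^{g+1-\gamma}$. By Lemma 5 and descending induction, $Q^aU(a)\ll Q^{g+1-\gamma/2}$ for all $a\le s_1$. Since $|S_d|\le U(0)$, we are done. $\square$

## Proof of Theorems 1 and 2

From now on the constants implied by $O(\cdot)$ are absolute, while $\ll$ keeps its meaning. One more auxiliary result is needed to remove the dependence on $C$. Write $N_Q(m)$ for $N(E,m)$ computed over $\mathbb F_Q$.

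**Lemma 6.** *Let $1\le m\le3g/2$. Then $(Q-1)N_Q(m)=\sum_i\pm\alpha_i^\nu$ for all $Q=q^\nu$, where the sum has at most $c^g$ terms and neither the signs nor the $\alpha_i$ depend on $\nu$.*

*Proof.* The number $(Q-1)N_Q(m)$ counts the line subbundles of degree $-m$ of $\mathcal V=\mathcal O\oplus\mathcal O(-E)$. There is a non-constant function of height at most $g+1$. Taking a power of it, we find a line bundle $\mathcal A$ with $5g\le\deg\mathcal A\le7g$ and sections $\sigma_1,\sigma_2$ with no common zero.

Let $T$ be the scheme of pairs $f_1,f_2\in\operatorname{Hom}(\mathcal V,\mathcal V\otimes\mathcal A)$ such that $f_i$ has trace $\sigma_i$ and $(f_1,f_2):\mathcal V^2\to\mathcal V\otimes\mathcal A$ has vanishing $2\times2$ minors. It is defined by $O(g)$ equations of degree $\le2$ in $O(g)$ variables. Katz [K] bounds the sum of the compactly supported Betti numbers of a scheme given by $r$ such equations in $N$ variables by $3\cdot4^{N+r}$. For $T$ this is at most $c^g$.

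The trace condition shows that $(f_1,f_2)$ vanishes nowhere on $T\times C$. Its image is thus $\mathcal L\otimes\mathcal A$ for a line subbundle $\mathcal L$ of $\mathcal V$, and $\deg\mathcal L=-m$ on an open and closed subscheme $T_m$.

Given $\mathcal L$ of degree $-m$, the trace map $\mathcal Hom(\mathcal V,\mathcal L\otimes\mathcal A)\to\mathcal A$ is onto. Its kernel is a line bundle of degree $\deg\mathcal A-2m\ge2g$. Each $f_i$ therefore ranges over an affine space of dimension $w=\deg\mathcal A-2m+1-g$. Thus $|T_m(\mathbb F_Q)|=Q^{2w}(Q-1)N_Q(m)$, and the trace formula gives the lemma. $\square$

*Proof of Theorem 2.* Write $Z(u)=P(u)/((1-u)(1-Qu))$ for the zeta function over $\mathbb F_Q$. Let $X_d$ be the sum of $Q^{l(D-E)}$ over the effective divisors $D$ of degree $d$. Removing the common part from pairs of effective divisors with difference equivalent to $E$ gives
$$\sum_dX_du^d=Z(u)\Big(1+(Q-1)\sum_mN_Q(m)u^m\Big).$$
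On the other hand, by Riemann–Roch
$$Q^{g-1-d}X_d=\sum_DQ^{l(W+E-D)}=\sum_D1+\sum_{0\ne\eta\in H^0(W+E)}\tau_d\big((\eta)\big).$$
Combining these, we get
$$1+(Q-1)\sum_mN_Q(m)u^m=Q^{1-g}\frac{(1-u)P(Qu)}{(1-Q^2u)P(u)}+Q^{1-g}\frac{1-u}{P(u)}\sum_dS_d(Qu)^d.\tag8$$

Let $\lambda_Q$ be the coefficient of $u^m$ in the first term on the right. By the Riemann Hypothesis, the coefficient of $u^j$ in $(1-u)/P(u)$ is $\ll Q^{j/2}$. If $\gamma>2$ we use Theorem 3 for $g/3\le d\le m$, and the bound $S_d\ll Q^g$ for $d<g/3$, where $m-d>g/6$. If $\gamma\le2$ the latter bound suffices for all $d$. Either way
$$(Q-1)N_Q(m)-\lambda_Q\ll Q^{m+2-\gamma/2}.\tag9$$

Factoring $P$ and expanding shows that $\lambda_Q$ also has the form in Lemma 6. Its number of terms is at most the coefficient of $u^m$ in $((1+u)/(1-u))^{2g+1}$, which is at most $2^m3^{2g+1}$.

The left side of (9) is therefore a sum of at most $c^g$ terms $\pm\alpha^\nu$. After cancelling equal terms of opposite sign, the generating series in $\nu$ has a pole at each remaining $\alpha^{-1}$. So (9) forces $|\alpha|\le q^{m+2-\gamma/2}$ for all of them, whatever its implicit constant may be. Taking $\nu=1$,
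$$(q-1)N(E,m)=\lambda_q+O\big(c^gq^{m+2-\gamma/2}\big).\tag{10}$$

It remains to evaluate $\lambda_q$. On the circle $|u|=q^{-3/2}$ we have $|P(qu)|\le4^g$ and $|P(u)|\ge4^{-g}$. The only pole of the first term of (8) inside this circle is at $u=q^{-2}$. Since $P(1/q)=Jq^{-g}$, Cauchy's formula gives
$$\lambda_q=\frac{Jq^{2(m+1-g)}}{(q-1)\zeta_K(2)}+O\big(16^gq^{1-g+3m/2}\big).\tag{11}$$
As $3m/2-g\le m-g/4$, Theorem 2 follows from (10) and (11). $\square$

*Proof of Theorem 1.* By the Riemann Hypothesis, $J\ge(\sqrt q-1)^{2g}$ and $\zeta_K(2)\le c^g$. The main term in Theorem 2 is thus at least $c^{-g}q^{2m-g}$.

Suppose $\gamma=g/15$. The main term then exceeds the error term once $m\ge29g/30+1+cg/\log q$. Take the least such $m$. If $m\le g$ then $N(E,m)>0$, and if $m>g$ the Riemann–Roch bound suffices.

Now suppose $\gamma<g/15$. Then there is a double cover $\pi:C\to C'$ over $\mathbb F_q$, with $C'$ of genus $g'<g/15$. There is also a divisor $D\sim E$ over $\overline{\mathbb F}_q$ of height $\le2g/5$. We can write $D=D_0+\pi^*F$ uniquely with $D_0$ effective and containing no fiber of $\pi$. Here $\deg D_0\le4g/5$.

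For a Galois automorphism $\sigma$, the difference $D-D^\sigma$ is the divisor of a function of height $\le4g/5$. This function comes from $C'$, for otherwise the Castelnuovo–Severi inequality would give $g<2g'+4g/5$. Hence $D_0^\sigma=D_0$ and $F^\sigma\sim F$. Over a finite field an invariant class contains a rational divisor, so we may replace $F$ by one.

Choose a rational effective divisor $F_1$ of degree $g'$ on $C'$. Since $\deg F\le0$, the divisor $F_1-F$ is equivalent to a rational effective divisor $F_2$. Then $E\sim D_0+\pi^*F_1-\pi^*F_2$, which has height at most $4g/5+2g'<14g/15$. $\square$

We next prove the Corollary. Take $m=\lfloor31g/32\rfloor$. By Theorem 2 with $E=0$, the number of elements of $K$ of height $m$ is at least
$$c^{-g}q^{2m-g}-O\big(c^gq^{m+2-g/30}\big).\tag{12}$$
The extension $K/k$ is simple [TW, Lemma 7]. Each intermediate field is determined by a monic factor of the minimal polynomial of a generator, so there are at most $2^g$ of them.

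Consider one of index $j\ge2$ and genus $g'$. Its elements of height $m$ in $K$ have polar divisors of degree $m'=m/j$ there. There are at most $c^gq^{m'}$ effective divisors of that degree, and each has $l\le1+\max(m'/2,\ m'-g')$. Since $g'\ge g/15$ when $j=2$, the proper intermediate fields together contain $O(c^gq^{m+1-g/15})$ elements of height $m$. This is absorbed by the error term in (12). Finally,
$$(2m-g)-(m+2-g/30)\ge g/480-3,$$
so a generator of height $m$ remains when $q$ and $g$ are large.

Lastly, we justify our remark on the constant $2/3$. Let $K$ be a separable quadratic extension of $\mathbb F_q(T)$ of large genus, with involution $\iota$, and let $H$ be the polar divisor of $T$. Put $j=\lfloor g/3\rfloor$. By the Riemann Hypothesis there is a place $v\ne\iota v$ of degree $2j$. Set $E=v-jH$.

Since $3j\le g$, Riemann–Roch gives $l(v+jH)=j+1=l(jH)$, so $v$ is a fixed part of $|v+jH|$. Suppose $D_+-D_-\sim E$ has height $m<2j$. Then $D_++\iota D_-+(2j-m)H$ lies in $|v+jH|$. Hence $v\le D_+$ or $v\le\iota D_-$, which is impossible as $\deg v>m$. Every divisor in the class of $E$ therefore has height at least $2\lfloor g/3\rfloor$.
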